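\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Remark}[Lemma]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\ce}{\mathcal E}
\newcommand{\cc}{\mathcal C}
\newcommand{\ca}{\mathcal A}
\newcommand{\cg}{\mathcal G}
\newcommand{\cs}{\mathcal S}
\newcommand{\cf}{\mathcal F}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Deg}{\operatorname{Deg}}
\newcommand{\htop}{h_{\rm top}}

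\begin{document}

\title[Geometric pressure in any dimension]{Geometric pressure for smooth maps with critical points in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 37D35, 37D25, 37C40.}

\begin{abstract}
We develop the thermodynamic formalism of the geometric potentials $-t\log|\det Df|$ for $C^\infty$ maps in any dimension, with no condition on the critical set. We show that finitely many full induced Markov maps with bounded distortion capture all ergodic measures whose entropy exceeds that of hypersurfaces by a fixed amount. For strongly transitive maps we deduce that the geometric pressure is real analytic, with a unique expanding equilibrium state, on the whole interval of $t$ where the entropy at equilibrium stays above that of hypersurfaces. For $C^\infty$ Viana maps this gives a unique and exponentially mixing equilibrium state for each $t\in[0,1)$. These states join the measure of maximal entropy to the SRB measure, and a periodic critical point forces a first order phase transition at $t=1$.
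\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a uniformly expanding map $f$, the theory of Sinai, Ruelle and Bowen attaches a single equilibrium state $\mu_t$ to each geometric potential $-t\log|\det Df|$, and the pressure is analytic in $t$. This family connects the two most studied invariant measures: $\mu_0$ has maximal entropy and $\mu_1$ is absolutely continuous. When $f$ has critical points the potential is unbounded. For $t>0$ the free energy need not be upper semicontinuous, so even existence is in doubt. On the interval these difficulties have been overcome with the Koebe principle and the Hofbauer tower, both of which rely on dimension one.

\smallskip
Here we treat the geometric potentials of $C^\infty$ maps in all dimensions. The setting is the variational principle over expanding measures of Pinheiro and Varandas \cite{PV}. The critical set may be flat, and nothing is assumed about its orbit. The role played on the interval by positive entropy is taken by entropy larger than $H(f)$, the entropy of hypersurfaces introduced by Buzzi (see \cite{Buz}).

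\smallskip
The main step is to show that \emph{entropy above $H(f)$ forces bounded distortion}, uniformly in the measure. We follow a typical orbit by Yomdin charts on which the Jacobian is also controlled. When a chart is nondegenerate at the orbit, it gives inverse branches of definite size and bounded distortion. When it is degenerate, the orbit lies very near one of few hypersurfaces, and then it produces entropy at a rate of at most about $H(f)$. So the first case has definite frequency. We turn this into finitely many full induced Markov maps which are first return maps in a natural extension. Comparing them with each other gives exponential tails, and the results follow from the theory of countable full shifts.

\smallskip
In Section~\ref{s:app} we apply this to maps with an absolutely continuous invariant measure, and in particular to Viana maps.

\subsection*{Historical background and related works}
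Geometric potentials of interval maps were studied by Bruin and Keller \cite{BK}, Pesin and Senti \cite{PS}, Bruin and Todd \cite{BT}, and Iommi and Todd \cite{IT}. Przytycki and Rivera-Letelier \cite{PR} proved analyticity of the pressure between the condensation and freezing points. Theorem~\ref{B} is a counterpart of their theorem in arbitrary dimension.

For maps with critical points in higher dimension, the general results concern H\"older potentials. Pinheiro and Varandas \cite{PV} proved that a strongly transitive map with non-degenerate critical set has at most one expanding equilibrium state, and they treated potentials of small oscillation for Viana maps. Other approaches are in \cite{ALP,LOP,Li}. The closest work is that of Delplanque and Li \cite{DL}. They prove strong positive recurrence and exponential mixing for the measures of maximal entropy, and for small bounded potentials, of $C^\infty$ maps satisfying a condition stronger than $\htop(f)>H(f)$. To our knowledge, existence of geometric equilibrium states for $0<t<1$ and analyticity of the pressure were not known even for Viana maps.

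We use several earlier ideas. Uniform liftability of measures of large entropy is the strategy of \cite{BT,IT} on the interval. The use of Yomdin's theory together with $H(f)$ is due to Buzzi \cite{Buz}. Reparametrizations that also control derivatives were developed by Burguet \cite{Bur2} and are used in \cite{DL}. Our domains are a form of Pinheiro's nested sets \cite{Pi}, built as Dobbs builds nice sets \cite{Do}. That a uniformly charged Pesin block should give exponential tails is the principle of Buzzi, Crovisier and Sarig \cite{BCS}.

\section{Statement of the main results}

Let $M$ be a compact Riemannian manifold of dimension $m\ge1$, isometrically embedded in a Euclidean space, and let $f:M\to M$ be a $C^\infty$ map. If $M$ has boundary, we assume that $f(M)$ lies in its interior. Put
$$X=\bigcap_{n\ge0}f^n(M),\qquad J=|\det Df|,\qquad \cc=\{J=0\}.$$
We call $f$ {\bf\em strongly transitive} if $\bigcup_n f^n(O)=X$ for each nonempty relatively open $O\subset X$, and {\bf\em exact} if each such $O$ has an iterate equal to $X$.

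Let $\|u\|_r=\max_{1\le j\le r}\sup\|D^ju\|$. A {\bf\em $k$-cell} of class $C^r$ is a $C^r$ map $\sigma:[0,1]^k\to M$ with $\|\sigma\|_r\le1$. Let $\cov(Z,n,\varepsilon)$ be the least number of Bowen balls $\{x:|f^jx-f^jy|<\varepsilon,\ 0\le j\le n\}$ that cover $Z$. The {\bf\em codimension one entropy} is $H=H(f)=\lim_{r\to\infty}H_r$, where
$$H_r=\lim_{\varepsilon\to0}\limsup_{n\to\infty}\frac1n\log\sup_\sigma\cov(\operatorname{image}\sigma,n,\varepsilon)$$
and $\sigma$ runs over the $(m-1)$-cells of class $C^r$. This is the number $H^{m-1}_{\rm top}(f)$ of \cite{Buz}, where maps with $\htop(f)>H$ are called entropy-expanding. Subdividing the cube shows that
\begin{equation}\label{e:Gamma}
0\le H\le(m-1)\Gamma(f),\qquad \Gamma(f)=\inf_{n\ge1}\tfrac1n\log^+\sup\|Df^n\|.
\end{equation}

Let $\ce(f)$ be the set of ergodic {\bf\em expanding measures}, that is, ergodic invariant probabilities whose Lyapunov exponents are all positive. For these, $\Lambda(\mu)=\int\log J\,d\mu$ is the sum of the exponents, so it is positive and uniformly bounded. An {\bf\em admissible potential} is a function
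$$\psi=\varphi-t\log J,\qquad \varphi\text{ H\"older continuous},\quad t\in\RR.$$
Its free energy and its {\bf\em expanding pressure} are
$$\cf_\psi(\mu)=h_\mu(f)+\int\psi\,d\mu,\qquad P(\psi)=\sup_{\mu\in\ce(f)}\cf_\psi(\mu).$$
A measure in $\ce(f)$ attaining the supremum is an {\bf\em expanding equilibrium state}. A sequence in $\ce(f)$ is {\bf\em maximizing} if its free energies tend to $P(\psi)$.

\begin{Definition}\label{d:high}
An admissible $\psi$ is a {\bf\em high entropy potential}, with threshold $h>H$, if
$$\sup\{\cf_\psi(\mu):\mu\in\ce(f),\ h_\mu(f)<h\}<P(\psi).$$
\end{Definition}

When $\ce(f)\neq\emptyset$, such an $h$ exists if and only if $\liminf h_{\mu_k}(f)>H$ for every maximizing sequence.

A {\bf\em full induced Markov map with bounded distortion} consists of a connected open set $U\subset M$, countably many disjoint open subsets of $U$, and a map $F=f^R$. On each subset $R$ is constant and $F$ is a diffeomorphism onto $U$ with $\|DF^{-1}\|\le1/10$. Moreover, there are $C,\chi>0$ such that
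$$\dist(f^{R-k}x,f^{R-k}y)+\Big|\log\frac{J(f^{R-k}x)}{J(f^{R-k}y)}\Big|\le Ce^{-\chi k}\dist(Fx,Fy)$$
for $x,y$ in the same subset and $1\le k\le R$. An $F$-invariant probability $\nu$ with $\int R\,d\nu<\infty$ is a {\bf\em lift} of the measure $(\int R\,d\nu)^{-1}\sum_{j\ge0}f^j_*(\nu|_{\{R>j\}})$.

A measure $\mu$ is {\bf\em exponentially mixing up to a period} if $\mu=\frac1q\sum_{j=0}^{q-1}f_*^j\mu'$, where $\mu'$ is $f^q$-invariant and $(f^q,\mu')$ has exponential decay of correlations for H\"older observables. It is exponentially mixing if one can take $q=1$.

\begin{maintheorem}\label{A}
Let $\psi$ be a high entropy potential and let $\mathcal V$ be a finite dimensional space of admissible potentials containing $\psi$.
\begin{enumerate}
\item The set of expanding equilibrium states of $\psi$ is finite and nonempty. Each has a lift with exponential tails to a full induced Markov map with bounded distortion, and is exponentially mixing up to a period.
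\item Near $\psi$, the function $P|_{\mathcal V}$ is the maximum of finitely many real analytic functions.
\item If $f$ is strongly transitive, the expanding equilibrium state is unique and $P|_{\mathcal V}$ is real analytic near $\psi$. If $f$ is exact, this state is exponentially mixing.
\end{enumerate}
\end{maintheorem}

For geometric potentials the hypothesis can be read from the graph of the convex function $P(t):=P(-t\log J)$. Let
$$I(f)=\{t\in\RR:\ P(t)-tP'(t^-)>H\ \text{ and }\ P(t)-tP'(t^+)>H\}.$$
So $t\in I(f)$ when every tangent line at $t$ meets the vertical axis above $H$. For $m=1$ we have $H=0$, and this condition describes the interval between the condensation and freezing points in \cite{PR}.

\begin{maintheorem}\label{B}
If $\htop(f)>H$, then $I(f)$ is an open interval containing $0$, and $-t\log J$ is a high entropy potential exactly when $t\in I(f)$. If $f$ is also strongly transitive, then $P$ is real analytic on $I(f)$, and each $t\in I(f)$ has a unique expanding equilibrium state $\mu_t$. It is exponentially mixing up to a period, and $P'(t)=-\Lambda(\mu_t)$.
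\end{maintheorem}

The next result says when this interval reaches the absolutely continuous measure.

\begin{maintheorem}\label{C}
Let $f$ be strongly transitive, with an ergodic absolutely continuous invariant probability $\mu_1$ of entropy $h_1>H$.
\begin{enumerate}
\item $[0,1)\subset I(f)$, $P(1)=0$ and $P'(1^-)=-h_1$. As $t\uparrow1$, we have $\mu_t\to\mu_1$ weakly and $h_{\mu_t}(f)\to h_1$.
\item Either $1\in I(f)$, so that $P$ is analytic at $1$ and $\mu_1$ is exponentially mixing up to a period, or there is a first order phase transition at $1$, with $P'(1^+)\ge-H$.
\item If $\cc$ contains a periodic point, the second alternative holds.
\end{enumerate}
\end{maintheorem}

Item (3) has no counterpart on the interval, where a periodic critical point is attracting. All of these theorems rest on the following one, which involves no potential and no transitivity.

\begin{maintheorem}\label{D}
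For every $h>H$ there are finitely many full induced Markov maps with bounded distortion, and a constant $C$, such that every ergodic measure of entropy at least $h$ is expanding and has a lift $\nu$ to one of them with $\int R\,d\nu\le C$.
\end{maintheorem}

Finite smoothness is not enough: for each finite $r$ there are $C^r$ interval maps of positive entropy with no measure of maximal entropy, or with infinitely many ergodic ones (see \cite{Buz}).

\smallskip
Viana maps \cite{Vi} are the small $C^3$ perturbations of $g_{a_0}$, where
$$g_a(\theta,x)=(d\theta,\ a+\alpha\sin2\pi\theta-x^2).$$
The choice of parameters is recalled in Section~\ref{s:viana}.

\begin{maincorollary}\label{E}
Let $f$ be a $C^\infty$ Viana map. There is an open interval containing $[0,1)$ on which $P$ is real analytic and $-t\log J$ has a unique expanding equilibrium state $\mu_t$. Each $\mu_t$ is exponentially mixing, and $\mu_t$ tends to the SRB measure as $t\uparrow1$.

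There are parameters $a$ arbitrarily close to $a_0$ for which $g_a$ has a first order phase transition at $t=1$. For these maps and all $t>1$, we have $P(t)=(1-t)\log d$ and there is no expanding equilibrium state.
\end{maincorollary}

So the endpoint $t=1$ cannot be improved for the class of Viana maps.

\section{Basic definitions}

Extend $f$ to a smooth compactly supported map of the ambient space, with Lipschitz constant $L\ge2$. Let $\hat f$ be the natural extension, acting on two-sided orbits $\hat x=(x_n)_{n\in\ZZ}$, and let $\hat\mu$ be the lift of an invariant measure $\mu$. We write $B(x,\delta)$ for geodesic balls. We use Katok's formula \cite{Ka}: for $\mu$ ergodic and $0<c<1$,
\begin{equation}\label{e:katok}
h_\mu(f)=\lim_{\varepsilon\to0}\liminf_{n\to\infty}\frac1n\log\inf\{\cov(Z,n,\varepsilon):\mu(Z)\ge c\}.
\end{equation}

\subsection{Inverse branches}
A {\bf\em branch} of order $|\gamma|=n$ on a connected open set $V$ in the interior of $M$ is a $C^1$ map $\gamma:V\to M$ with $f^n\gamma=\mathrm{id}$. It is an open embedding. Two branches on $V$ of the same order either coincide or have disjoint images. Since $\vol\gamma(V)\ge L^{-mn}\vol V$, there are finitely many of each order. For $1\le k\le n$, define the {\bf\em truncation} $\gamma^{[k]}=f^{n-k}\gamma$ and put
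$$\Delta_k(\gamma)=\sup_V\max\big\{\|D\gamma^{[k]}\|,\ \|D(\log J\circ\gamma^{[k]})\|\big\}.$$
If $\beta$ is a branch of positive order with values in $V$, the chain rule gives
\begin{equation}\label{e:comp}
\Delta_k(\gamma\beta)=\Delta_k(\beta)\ \ (k\le|\beta|),\qquad
\Delta_{|\beta|+k}(\gamma\beta)\le\Delta_k(\gamma)\,\Delta_{|\beta|}(\beta).
\end{equation}

\begin{Remark}\label{r:exp}
Let $\mu$ be ergodic. Suppose that on a set of positive $\hat\mu$-measure we have $\|Df^k(x_{-k})^{-1}\|\le Ce^{-\chi k}$ for all $k$, with $\chi>0$. Birkhoff's theorem for $\hat f^{-1}$ gives $\int\log J\,d\mu\ge m\chi$, so $\log\|Df^{-1}\|$ is integrable. Kingman's theorem then shows that all exponents are at least $\chi$. Thus $\mu\in\ce(f)$.
\end{Remark}

\subsection{Smooth parametrizations}
Let $Q=[0,1]^m$ and fix $r\ge2$. A $C^r$ map $\theta:Q\to Q$ is a {\bf\em reparametrization} if $\|D\theta\|\le1/2$ and $\|u\theta\|_r\le\|u\|_r$ for every $C^r$ map $u$ on $Q$. These maps are closed under composition, and every $\theta$ with $\|\theta\|_r$ small enough is one. We use two results of Yomdin and Gromov \cite{Yom,Gr,Bur1}.
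\begin{enumerate}
\item[(Y1)] A compact semialgebraic subset of $[-3,3]^m$ of dimension at most $k$ is the union of the images of boundedly many maps $u:[0,1]^k\to\RR^m$ with $\|u\|_r\le1$. The bound depends only on $m$, $r$, and the number and degrees of the defining polynomials.
\item[(Y2)] For a $C^r$ map $g$ from $Q$ to a Euclidean space, the set $\{|g|\le1\}$ is covered by the images of at most $c_*\max(1,\sup\|D^rg\|)^{m/r}$ reparametrizations $\theta$ with $\|g\theta\|_r\le1$. Here $c_*$ depends only on $r$ and the dimensions.
\end{enumerate}
The usual form of (Y2) has $\|\theta\|_r\le1$. A fixed subdivision of $Q$ gives the form above.

\subsection{Full shifts}
Let $\Sigma=\ca^{\NN}$ with $\ca$ finite or countable. Let $\Phi:\Sigma\to\RR$ have oscillation $v_n\le C\vartheta^n$ on cylinders of length $n$, for all $n\ge1$ and some $\vartheta<1$. Writing $S_n$ for Birkhoff sums, its pressure is
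$$P_\Sigma(\Phi)=\lim_n\frac1n\log\sum_{w\in\ca^n}\sup_{[w]}e^{S_n\Phi}.$$
It is finite exactly when the sum for $n=1$ is finite. In that case the following hold (\cite[Chapter 2]{MU}, \cite{Sa}).
\begin{enumerate}
\item[(S1)] There is a unique invariant probability $\nu_\Phi$, the Gibbs measure, such that $\nu_\Phi[w]\asymp e^{S_n\Phi-nP_\Sigma(\Phi)}$ on each cylinder $[w]$ of length $n$. The constants depend only on $\sum v_n$. This measure is mixing, and the logarithm of its Jacobian has exponentially small oscillations as above.
\item[(S2)] If $\nu$ is invariant and $\int|\Phi|\,d\nu<\infty$, then $h_\nu+\int\Phi\,d\nu\le P_\Sigma(\Phi)$, with equality if and only if $\nu=\nu_\Phi$.
\item[(S3)] On a finite dimensional space of such functions, $P_\Sigma$ is real analytic in the interior of the set where it is finite. Its derivative there is integration against $\nu_\Phi$.
\end{enumerate}

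\section{Bounded distortion for measures of large entropy}

In this section $\kappa>0$ is a small number and $b=2m\log L$. We choose $r\ge2$ so that
\begin{equation}\label{e:r}
H_r\le H+\kappa,\qquad \frac{2mb}{r-1}\le\kappa.
\end{equation}
All cells are of class $C^r$.

\subsection{Almost critical values}
For an $m$-cell $\sigma$, let $\Deg_\eta\sigma$ be the set of $s\in Q$ such that $\dist(s,\partial Q)\le\eta$ or $|\det D\sigma(s)|\le\eta$.

\begin{Lemma}\label{l:sard}
For every $\varepsilon>0$ and all large $N$ there is $\eta>0$ such that, for every $m$-cell $\sigma$,
$$\cov\big(X\cap\sigma(\Deg_\eta\sigma),N,\varepsilon\big)\le e^{(H+3\kappa)N}.$$
\end{Lemma}

\begin{proof}
Here $C$ denotes constants depending only on $M$, $X$ and $r$, and $\eta$ is small. Fix finitely many smooth embeddings $\xi$ of the closed ball of radius $3$ of $\RR^m$ into the interior of $M$, such that the sets $\xi(B(0,1))$ cover $X$. Cut $Q$ into at most $C\eta^{-m/(r-1)}$ cubes $Q'$ of side at most $\eta^{1/(r-1)}$.

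If $\sigma(Q')$ meets $X$, it lies in some $\xi(B(0,2))$. A Taylor polynomial $v$ of degree $r-1$ of $\xi^{-1}\sigma$ is then $C\eta$-close to $\xi^{-1}\sigma$ in $C^1(Q')$. Hence $Q'\cap\Deg_\eta\sigma$ is contained in
$$E=\{s\in Q':\ \dist(s,\partial Q)\le\eta\ \text{ or }\ |\det Dv(s)|\le C\eta\}.$$
We have $\vol v(E)\le\int_E|\det Dv|\le C\eta$. So every point of $v(E)$ is within $C\eta^{1/m}$ of the boundary of $v(E)$. This boundary is a compact semialgebraic set of dimension at most $m-1$. It has bounded complexity, by the Tarski--Seidenberg theorem. By (Y1), its image under $\xi$ is covered by $C$ cells of dimension $m-1$.

Thus $X\cap\sigma(\Deg_\eta\sigma)$ lies within $C\eta^{1/m}$ of a union of $C\eta^{-m/(r-1)}$ such cells. Choose $\eta$ so that this distance equals $\varepsilon L^{-N}/2$. For large $N$, the covering number in the statement is at most $C(\varepsilon)L^{m^2N/(r-1)}e^{(H_r+\kappa/2)N}$. Now apply \eqref{e:r}.
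\end{proof}

\begin{Corollary}\label{c:cv}
If $\mu$ is ergodic and $h_\mu(f)>H$, then $\mu\big(f^n(X\cap\{\det Df^n=0\})\big)=0$ for all $n$.
\end{Corollary}

\begin{proof}
Take $\kappa$ with $H+3\kappa<h_\mu(f)$. Cover $X$ by finitely many smooth embeddings $\iota:Q\to M$, so small that the maps $\sigma=f^n\iota$ are cells. For every $\eta$, the set in question lies in the union of the sets $X\cap\sigma(\Deg_\eta\sigma)$. Positive measure would contradict \eqref{e:katok} and Lemma~\ref{l:sard}.
\end{proof}

\subsection{Cells with controlled Jacobian}
The function $G=J^2/L^{2m}$ is smooth, with values in $[0,1]$. Put $\ell=\lfloor-\log G\rfloor$. Given an integer $\ell_0\ge1$, let $\ell^*$ equal $\ell$ where $\ell\ge\ell_0$, and $0$ elsewhere.

\begin{Lemma}\label{l:step}
There are $\varepsilon>0$ and arbitrarily large $N$ such that the following holds for all sufficiently large $\ell_0$. Let $\sigma$ be an $m$-cell, let $B$ be an $(N,\varepsilon)$-Bowen ball, and let $l_0,\dots,l_{N-1}$ be integers in $\{0\}\cup[\ell_0,\infty)$. Then
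\begin{equation}\label{e:set}
\{s\in Q:\ \sigma(s)\in B,\ \ \ell^*(f^j\sigma(s))=l_j\text{ for }0\le j<N\}
\end{equation}
is covered by the images of at most $\exp(3\kappa N+\frac\kappa b\sum_jl_j)$ reparametrizations $\theta$ such that $f^N\sigma\theta$ is a cell and
$$\|D(Gf^j\sigma\theta)\|\le e^{-l_j}\quad\text{whenever }l_j\ne0.$$
\end{Lemma}

\begin{proof}
We first follow the Bowen ball, by Yomdin's argument. By \eqref{e:r} there is $q$ with $c_*(2L^q)^{m/r}\le e^{2\kappa q}$. The derivative $D^j(f^qu)$ is $Df^q\cdot D^ju$ plus terms of degree at least two in the derivatives of $u$. So there is $\varepsilon\in(0,1/2)$ such that $\|u\|_r\le\varepsilon$ implies $\|f^qu\|_r\le2L^q\varepsilon$. Let $N$ be a multiple of $q$ with $\lceil1/\varepsilon\rceil^m\le e^{\kappa N}$, and let $y$ be the center of $B$.

Start with $\lceil1/\varepsilon\rceil^m$ homotheties $\theta$ covering $Q$, so that $\|\sigma\theta\|_r\le\varepsilon$. Given $\theta$ with $\|f^{iq}\sigma\theta\|_r\le\varepsilon$, apply (Y2) to
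$$g=\varepsilon^{-1}\big(f^{(i+1)q}\sigma\theta-f^{(i+1)q}y\big)$$
and replace $\theta$ by its compositions with the resulting maps. There are at most $e^{2\kappa q}$ of them. After $N/q$ steps we have at most $e^{3\kappa N}$ reparametrizations covering $\sigma^{-1}(B)$, with $\|f^N\sigma\theta\|_r\le\varepsilon$.

Next we control the Jacobian. Let $A\ge1$ bound $\|Gf^j\sigma'\|_r$ for all $m$-cells $\sigma'$ and all $j<N$. For each $j$ with $l_j\neq0$ in turn, refine each $\theta$ by applying (Y2) to $g=e^{l_j}Gf^j\sigma\theta$. We have $|g|\le1$ at the points that $\theta$ sends into \eqref{e:set}. The number of maps is multiplied by at most $c_*(Ae^{l_j})^{m/r}$. For large $\ell_0$ this is at most $e^{2ml_j/r}\le e^{\kappa l_j/b}$. Composing with a reparametrization preserves the earlier bounds.
\end{proof}

Put $A'=Ae^{\ell_0}$. If $s$ belongs to \eqref{e:set} and $x=\sigma(s)$, then each of these maps $\theta$ satisfies
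\begin{equation}\label{e:rel}
\sup_Q\|D(Gf^j\sigma\theta)\|\le A'\,G(f^jx)\qquad(0\le j<N).
\end{equation}
Indeed, if $l_j\ne0$ then $G(f^jx)>e^{-l_j-1}$. If $l_j=0$, then $G(f^jx)>e^{-\ell_0}$ and the left side is at most $A$.

\subsection{A uniformly charged block}
Given $\delta,C_0,\chi>0$, let $K_n$ be the set of orbits $\hat x$ for which some branch $\gamma$ of order $n$ on $B(x_0,\delta)$ satisfies
$$\gamma(x_0)=x_{-n},\qquad \Delta_k(\gamma)\le C_0e^{-2\chi k}\quad(1\le k\le n).$$
These sets decrease with $n$. They are closed, by the Arzel\`a--Ascoli and inverse function theorems. Let $K=\bigcap_nK_n$.

\begin{Proposition}\label{p:block}
For every $h>H$ there are $\delta,\chi,\tau>0$ and $C_0\ge1$ such that every ergodic $\mu$ with $h_\mu(f)\ge h$ is expanding and satisfies $\hat\mu(K)\ge\tau$.
\end{Proposition}

\begin{proof}
Take $\kappa$ with $H+11\kappa<h$, and $r$ as in \eqref{e:r}. Take $\varepsilon$ and $N$ from Lemma~\ref{l:step}, with $N$ so large that Lemma~\ref{l:sard} provides an $\eta<1$, that $e^{\kappa N}\ge2$, and that $\cov(X,N,\varepsilon)\le L^{(m+1)N}$. Then take $\ell_0$ large enough for Lemma~\ref{l:step} and for
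\begin{equation}\label{e:l0}
1+\sum_{l\ge\ell_0}e^{-\kappa l/b}\le e^\kappa.
\end{equation}
Put $\tau_0=\kappa/((m+1)\log L)$ and $\tau=\tau_0/N$.

Fix a finite family of $m$-cells covering $X$, and a minimal cover $\mathcal B$ of $X$ by $(N,\varepsilon)$-Bowen balls. For each $m$-cell $\sigma$, fix a cover $\mathcal B(\sigma)$ as in Lemma~\ref{l:sard}. Fix also a family of reparametrizations for each set of data in Lemma~\ref{l:step}.

\smallskip\noindent\emph{Step 1: chains of cells.}
Let $x\in X$ have an orbit avoiding $\cc$. We define cells $\sigma_i$ and points $s_i\in Q$ with $\sigma_i(s_i)=f^{iN}x$, taking $\sigma_0$ from the fixed family. Call $i$ {\bf\em regular} if $s_i\notin\Deg_\eta\sigma_i$. Choose a ball containing $f^{iN}x$, from $\mathcal B$ if $i$ is regular and from $\mathcal B(\sigma_i)$ otherwise. Apply Lemma~\ref{l:step} to $\sigma_i$, this ball, and $l_j=\ell^*(f^{iN+j}x)$. It gives $\theta_{i+1}$ and $s_{i+1}$ with $\theta_{i+1}(s_{i+1})=s_i$. Set $\sigma_{i+1}=f^N\sigma_i\theta_{i+1}$.

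\smallskip\noindent\emph{Step 2: regular indices give branches.}
Let $i\ge1$ be regular. All singular values of $D\sigma_i(s_i)$ exceed $\eta$, the point $s_i$ is $\eta$-far from $\partial Q$, and $\|\sigma_i\|_2\le1$. So there are $\delta_0>0$, depending only on $\eta$ and $M$, and a local inverse $\zeta:B(f^{iN}x,\delta_0)\to Q$ of $\sigma_i$ with $\zeta(f^{iN}x)=s_i$ and $\|D\zeta\|\le2/\eta$. The map $\gamma=\sigma_0\theta_1\cdots\theta_i\zeta$ is a branch of order $iN$ sending $f^{iN}x$ to $x$.

For $1\le k\le iN$, write $iN-k=aN+j$ with $0\le j<N$. Then
$$\gamma^{[k]}=(f^j\sigma_a\theta_{a+1})\circ(\theta_{a+2}\cdots\theta_i\zeta).$$
The derivative of the second factor is at most $4\eta^{-1}2^{-k/N}$. By \eqref{e:rel},
$$\|D\gamma^{[k]}\|\le4\eta^{-1}L^N2^{-k/N},\qquad
\|D(G\gamma^{[k]})\|\le4\eta^{-1}A'2^{-k/N}G(f^{iN-k}x).$$
If $\delta\le\min(\delta_0,\eta/(8A'))$, the second bound gives $G\gamma^{[k]}\ge G(f^{iN-k}x)/2$ on $B(f^{iN}x,\delta)$. Since $\log J-\frac12\log G$ is constant, on this ball we obtain
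$$\Delta_k(\gamma)\le C_0e^{-2\chi k},\qquad\text{where } C_0=4\eta^{-1}\max(L^N,A'),\quad 2\chi=\frac{\log2}N.$$
Therefore, if $x_0=x$ and $i$ is regular, then $\hat f^{iN}\hat x\in K_{n_0}$ for every $n_0\le iN$.

\smallskip\noindent\emph{Step 3: few orbits have few regular indices.}
Let $Z_n$ be the set of $x$ that have at most $\tau_0n$ regular indices $i<n$ and satisfy $\sum_{j<nN}\ell^*(f^jx)\le bnN$. We count the chains $(\sigma_0,\theta_1,\dots,\theta_n)$ of points of $Z_n$.
\begin{itemize}
\item There are at most $2^n\le e^{\kappa nN}$ sets of regular indices.
\item There are at most $e^{2\kappa nN}$ sequences $(l_j)_{j<nN}$ of values of $\ell^*$. Indeed, each has weight $\exp(-\frac\kappa b\sum l_j)\ge e^{-\kappa nN}$, and the total weight is at most $e^{\kappa nN}$ by \eqref{e:l0}.
\item The successive choices of balls contribute a factor of at most
$$e^{(H+3\kappa)nN}L^{(m+1)N\tau_0n}=e^{(H+4\kappa)nN}.$$
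\item The successive choices of $\theta_i$ contribute a factor of at most $e^{4\kappa nN}$.
\end{itemize}
So there are $O(e^{(H+11\kappa)nN})$ chains. For each of them, all the maps $f^k\sigma_0\theta_1\cdots\theta_n$ with $k\le nN$ are $L^N$-Lipschitz. Hence, for every $\varepsilon'>0$,
\begin{equation}\label{e:count}
\cov(Z_n,nN,\varepsilon')\le C(N,\varepsilon')\,e^{(H+11\kappa)nN}.
\end{equation}

\smallskip\noindent\emph{Step 4: conclusion.}
Suppose first that $\mu$ is expanding. Then $\int\ell\,d\mu\le b-2\Lambda(\mu)<b$. If $\hat\mu(K)<\tau$, then $\hat\mu(K_{n_0})<\tau$ for some $n_0$. By Birkhoff's theorem, for all large $n$ the inequalities
$$\sum_{j<nN}\ell(x_j)\le bnN,\qquad n_0+\#\{j<nN:\hat f^j\hat x\in K_{n_0}\}\le\tau_0n$$
hold on a set of $\hat\mu$-measure greater than $1/2$. By Step 2, almost all of this set projects into $Z_n$. Now \eqref{e:katok} and \eqref{e:count} give $h_\mu(f)\le H+11\kappa<h$, a contradiction.

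It remains to see that $\mu$ must be expanding. Repeat Steps 1--4 with $\ell^*$ replaced by $0$, omitting the Jacobian part of Lemma~\ref{l:step} and replacing $\Delta_k(\gamma)$ by $\sup\|D\gamma^{[k]}\|$. Chains are now defined for every $x\in X$, and no bound on $\int\ell\,d\mu$ is used. So $\hat\mu$ charges the corresponding block, and Remark~\ref{r:exp} applies.
\end{proof}

\section{Full induced Markov maps}\label{s:induced}

Fix $h>H$ and the constants of Proposition~\ref{p:block}. Decreasing $\delta$, we assume that balls of radius at most $\delta$ centered in $X$ are geodesically convex.

\subsection{A cyclic extension}
To exclude short returns, choose $T\in\NN$ with $C_0e^{-\chi T}\le1/10$ and consider the map
$$(x,j)\mapsto(f(x),j+1)\quad\text{on } M\times\ZZ/T\ZZ.$$
It commutes with the rotation $\varrho(x,j)=(x,j+1)$. Projection sends its ergodic measures onto those of $f$, and preserves entropy, exponents and integrals of potentials. So the conclusion of Proposition~\ref{p:block}, the pressure $P(\psi)$ and the inequality in Definition~\ref{d:high} are the same for the extension. The expanding equilibrium states of $f$ are the projections of those of the extension.

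\emph{All induced maps below are built for the extension}, for which we keep the letters $f$, $X$ and $K$. Hypotheses of transitivity always refer to the original map.

\subsection{Nested sets}
Let $\rho=\delta/5$, $p\in X$, $B=B(p,\rho)$ and $V=B(p,4\rho)$. Put $c_k=1/10$ if $T$ divides $k$, and $c_k=C_0$ otherwise. A branch $\gamma$ on $V$ of positive order is {\bf\em good} if
$$\Delta_k(\gamma)\le c_ke^{-\chi k}\qquad(1\le k\le|\gamma|).$$
Truncations of good branches are good. Let $\cg$ be the set of good branches with $\gamma(V)\subset V$.

If a good branch has an image meeting $V$, its order is a multiple of $T$, so $\|D\gamma\|\le1/10$ and $\diam\gamma(V)<\rho$. Together with \eqref{e:comp}, this gives three properties.
\begin{enumerate}
\item[(G1)] A good branch whose image meets $B(p,3\rho)$ belongs to $\cg$.
\item[(G2)] If $\gamma$ is good and $\beta\in\cg$, then $\gamma\beta$ is good.
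\item[(G3)] Let $\gamma$ be any branch on $V$ with $\Delta_k(\gamma)\le C'e^{-\chi k}$ for all $k$. If $u\in\cg$ and $10^{n-1}\ge C'$, then $\gamma u^n$ is good.
\end{enumerate}
Let $U$ be the connected component of $B\cup\bigcup_{\gamma\in\cg}\gamma(B)$ that contains $B$. Let $\cs$ be the semigroup of all $\gamma\in\cg$ with $\gamma(U)\subset U$. Let $\ca$ be the set of elements of $\cs$ that are not compositions of two elements of $\cs$.

\begin{Lemma}\label{l:nested}
\begin{enumerate}
\item $U\subset B(p,2\rho)$.
\item If $\gamma$ is good, and $\gamma(\overline U)$ meets $U$ or $\gamma(U)$ meets $\overline U$, then $\gamma\in\cs$.
\item The sets $a(U)$, $a\in\ca$, are pairwise disjoint. So $\cs$ is the free semigroup on $\ca$, and at most $L^{mn}$ elements of $\ca$ have order $n$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Define $U_n$ as $U$, using only the set $\cg_n$ of elements of $\cg$ of order at most $n$. Then $U_0=B$ and $U=\bigcup U_n$. Assume that $U_k\subset B(p,2\rho)$ for $k<n$. Let $W$ be a component of $\bigcup_{\gamma\in\cg_n}\gamma(B)$. Among the $\gamma\in\cg_n$ with $\gamma(B)\subset W$, let $\gamma_0$ have the least order $j$.

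Suppose that $\gamma\in\cg_n$, that $\gamma(B)\subset W$, and that $\gamma(B)$ meets $\gamma_0(U_{n-j})$. Put $\gamma'=f^j\gamma$. Then $\gamma'(B)$ meets $U_{n-j}$, so by (G1) the branch $\gamma'$ is the identity or lies in $\cg_{n-j}$. In both cases $\gamma'(B)\subset U_{n-j}$. The branches $\gamma$ and $\gamma_0\gamma'$ agree at a point, so they coincide, and $\gamma(B)\subset\gamma_0(U_{n-j})$.

As $W$ is connected, it follows that $W\subset\gamma_0(U_{n-j})$, and so $\diam W<\rho$. The set $U_n$ is the union of $B$ and the components $W$ that meet $B$. This completes the induction.

(2) In both cases $\gamma(U)$ meets $U$, because $\gamma$ is continuous and open. So $\gamma\in\cg$ by (G1). By (G2), $\gamma(U)$ is a connected union of sets $\gamma'(B)$ with $\gamma'\in\cg$. Hence it lies in $U$.

(3) Suppose that $a(U)$ meets $a'(U)$ and $|a|\le|a'|$. By (2), $\gamma=f^{|a|}a'$ is the identity or lies in $\cs$, and $a'=a\gamma$. Thus $a'=a$. The bound on the number of elements follows by comparing volumes.
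\end{proof}

Define $R=|a|$ and $F=f^R$ on $a(U)$, for $a\in\ca$. This is a full induced Markov map with bounded distortion. We identify $\cs$ with the finite words in $\ca$. On $\Sigma=\ca^{\NN}$, define $R(a_0a_1\cdots)=|a_0|$ and
$$\pi(a_0a_1\cdots)=\lim_n a_0\cdots a_n(p)\in\overline U.$$
For an admissible $\psi$, the {\bf\em induced potential} is $\Psi=(S_R\psi)\circ\pi$. For $w\in\cs$, put $\Psi_w=S_{|w|}\psi(w(p))$. By the definition of good branches, the functions $S_{|w|}\psi\circ w$ are uniformly H\"older on $V$. Also $1\le|\det Df^{|w|}|\le L^{m|w|}$ on $w(V)$. So $\Psi$ has exponentially small oscillations on cylinders, and there is $C_\psi$ such that
\begin{equation}\label{e:dist}
|\Psi|\le C_\psi R,\qquad |S_{|w|}\psi\circ w-\Psi_w|\le C_\psi\ \text{ on }V.
\end{equation}

\subsection{First returns and proof of Theorem~\ref{D}}
Consider the Borel set
$$\Omega=\{\hat x:\ x_0\in U,\text{ and for each $n\ge1$ a good branch of order $n$ sends $x_0$ to $x_{-n}$}\}.$$
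By the choice of $T$ and $\rho$, it contains all $\hat x\in K$ with $x_0\in B$.

Let $\hat x\in\Omega$ and $n\ge1$. Then $\hat f^n\hat x\in\Omega$ if and only if $x_0\in w(U)$ for some $w\in\cs$ of order $n$. One direction is Lemma~\ref{l:nested}(2) and the other is (G2). So \emph{the first return map of $\hat f$ to $\Omega$ projects to $F$}.

An orbit that returns infinitely often in both directions is determined by its itinerary in $\ca^{\ZZ}$. Let $\mu$ be ergodic with $\hat\mu(\Omega)>0$. We then say that $\mu$ {\bf\em charges} $\Omega$. It is expanding, by Remark~\ref{r:exp}. Its {\bf\em induced measure} is the law $\nu$ on $\Sigma$ of the future itinerary under $\hat\mu(\,\cdot\,|\,\Omega)$. The formulas of Kac and Abramov show that $\pi_*\nu$ is a lift of $\mu$ and that
\begin{equation}\label{e:kac}
\int R\,d\nu=\frac1{\hat\mu(\Omega)},\qquad h_\nu=\frac{h_\mu(f)}{\hat\mu(\Omega)},\qquad\int\Psi\,d\nu=\frac{\int\psi\,d\mu}{\hat\mu(\Omega)}.
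\end{equation}

If some measure charges $\Omega$, then some point of $U$ has an infinite itinerary. A long initial word $u$ of this itinerary satisfies
\begin{equation}\label{e:u}
u\in\cs,\qquad u(V)\subset U.
\end{equation}
In that case every ergodic, fully supported $\nu$ on $\Sigma$ with $\int R\,d\nu<\infty$ is the induced measure of a unique ergodic $\mu$. Indeed, almost every sequence contains $u$ infinitely often, so $\pi$ sends all its shifts into $U$. The two-sided extension of $\nu$ therefore defines a measure on $\Omega$ that is invariant under the first return map, and we spread it along orbits.

\begin{proof}[Proof of Theorem~\ref{D}]
Cover $X$ by finitely many balls $B(p_i,\rho)$, with a $\varrho$-invariant set of centers. Write $V_i,U_i,\cs_i,\ca_i,\Sigma_i,\Omega_i$ for the objects above, and discard the indices for which no measure charges $\Omega_i$. By Proposition~\ref{p:block} there is $\tau_1>0$ such that
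\begin{equation}\label{e:capture}
\max_i\hat\mu(\Omega_i)\ge\tau_1\quad\text{for every ergodic $\mu$ with }h_\mu(f)\ge h.
\end{equation}
By \eqref{e:kac}, the corresponding lift has mean return time at most $1/\tau_1$. Each $U_i$ lies in one copy of $M$, so each of these induced maps is also an induced map of the original system.
\end{proof}

We keep this finite family from now on. The rotation $\varrho$ acts on its indices. For each $i$, fix $u_i$ as in \eqref{e:u}.

\subsection{Comparing the induced maps}
Write $i\to j$ if there is a branch $\beta$ on $V_j$, of positive order and with all $\Delta_k(\beta)$ finite, such that $\beta(V_j)\subset U_i$. This relation is transitive and is preserved by $\varrho$. Moreover,
\begin{equation}\label{e:link}
x\in V_i,\quad f^nx\in\pi(\Sigma_j),\quad\det Df^n(x)\ne0\quad\Longrightarrow\quad i\to j.
\end{equation}
To see this, take $\beta=u_i\beta_0w$, where $\beta_0$ is the local inverse of $f^n$ at $x$ and $w$ is a long initial word of a code of $f^nx$.

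\begin{Lemma}\label{l:force}
If $i\to j\to i$, there is $w\in\cs_j$ with the following property. If an ergodic $\mu$ charges $\Omega_j$, with induced measure $\nu$ on $\Sigma_j$, then $\hat\mu(\Omega_i)\ge\hat\mu(\Omega_j)\,\nu[w]$.
\end{Lemma}

\begin{proof}
Let $\beta:V_j\to U_i$ and $\beta':V_i\to U_j$ be the given branches. By \eqref{e:comp} there is $C'$ such that $\Delta_k(\gamma\beta')\le C'e^{-\chi k}$ for all $k$ and all good branches $\gamma$ on $V_j$. By (G3) there is $n$ such that all the branches $\gamma\beta'u_i^n$ are good on $V_i$. By (G3) again, there is $n'$ such that
$$w=\beta'u_i^n\beta u_j^{n'}$$
is good on $V_j$. Its image lies in $U_j$, so $w\in\cs_j$.

Let $\hat x\in\Omega_j$ with $x_0\in w(U_j)$, and put $k=|\beta'u_i^n|$. Then $x_k\in\beta(V_j)\subset U_i$. The past of $x_k$ is given by branches $\gamma\beta'u_i^n$ as above and their truncations. So $\hat f^k\hat x\in\Omega_i$. The inequality follows from the invariance of $\hat\mu$.
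\end{proof}

\begin{Lemma}\label{l:trans}
Suppose that the original map is strongly transitive. If $\Omega_i$ and $\Omega_j$ are each charged by an ergodic measure of entropy greater than $H$, then $i\to\varrho^kj\to i$ for some $k$.
\end{Lemma}

\begin{proof}
Points of $V_i$ have preimages of all orders, so $V_i\subset X$. The set $\pi(\Sigma_j)$ has positive mass for a measure of entropy greater than $H$. Hence it contains a point whose projection $y\in M$ avoids all the null sets of Corollary~\ref{c:cv}. By strong transitivity, some point in the projection of $V_i$ is mapped to $y$ by an iterate, and the derivative of that iterate is invertible. By \eqref{e:link}, $i\to\varrho^kj$ for some $k$.

In the same way $j\to\varrho^{k'}i$ for some $k'$. So $\varrho^kj\to\varrho^{k+k'}i$ and $i\to\varrho^{k+k'}i$. Iterating the last relation and using $\varrho^T=\mathrm{id}$, we get $\varrho^kj\to i$.
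\end{proof}

\section{Existence and uniqueness of expanding equilibrium states}

\subsection{Induced pressure}
In this subsection $\psi$ is any admissible potential. On each $\Sigma_i$ we put $\Phi=\Psi-P(\psi)R$.

Let $W\subset\cs_i$ be a nonempty set of branches of one order $n$. Their images are disjoint, so they define a compact subset of $\overline{U_i}$ on which $f^n$ is conjugate to the full shift on $W$. Take a Bernoulli measure on this set and average its first $n$ images under $f$. We call the result a {\bf\em horseshoe measure} of $W$. It is ergodic and expanding. By \eqref{e:dist}, the weights proportional to $e^{\Psi_w}$ give a horseshoe measure $\mu$ with
\begin{equation}\label{e:horse}
\cf_\psi(\mu)\ge\frac1n\Big(\log\sum_{w\in W}e^{\Psi_w}-C_\psi\Big).
\end{equation}

\begin{Lemma}\label{l:neg}
$P_{\Sigma_i}(\Phi)\le0$ for every $i$.
\end{Lemma}

\begin{proof}
By \eqref{e:horse}, the sum of $e^{\Psi_w}$ over all $w\in\cs_i$ of order $n$ is at most $e^{C_\psi+nP(\psi)}$. Let $\varepsilon>0$. Since $\cs_i$ is free, the numbers
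$$Z_k(\varepsilon)=\sum_{w\in\ca_i^k}e^{\Psi_w-(P(\psi)+\varepsilon)|w|}$$
are summable in $k$. So $P_{\Sigma_i}(\Phi-\varepsilon R)\le0$. By (S1), $Z_k(\varepsilon)$ is bounded independently of $k$ and $\varepsilon$. Let $\varepsilon\downarrow0$.
\end{proof}

Call $i$ {\bf\em active} for $\psi$ if some maximizing sequence satisfies $\inf_k\hat\mu_k(\Omega_i)>0$.

\begin{Lemma}\label{l:words}
If $i$ is active, then $P_{\Sigma_i}(\Phi)=0$. For every maximizing sequence with $\inf_k\hat\mu_k(\Omega_i)>0$, the induced measures satisfy $\liminf_k\nu_k[w]>0$ for each $w\in\cs_i$.
\end{Lemma}

\begin{proof}
By \eqref{e:kac}, $\varepsilon_k:=-h_{\nu_k}-\int\Phi\,d\nu_k$ tends to $0$. So $P_{\Sigma_i}(\Phi)=0$, by (S2) and Lemma~\ref{l:neg}. Let $\nu=\nu_\Phi$.

The partition into cylinders of length $n$ has $\nu_k$-entropy at least $nh_{\nu_k}$. This entropy is finite, because $R$ is integrable and at most $L^{mj}$ symbols have order $j$. The Gibbs property gives a constant $C$, independent of $n$ and $k$, such that
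$$\sum_{v\in\ca_i^n}\nu_k[v]\log\frac{\nu_k[v]}{\nu[v]}\le n\varepsilon_k+C.$$
Let $E_n$ be the union of the cylinders of length $n$ in which the word $w$ does not occur. By the log-sum inequality, the left side is at least $-\nu_k(E_n)\log\nu(E_n)-\log2$.

If $\nu_k[w]\to0$ along a subsequence, then $\nu_k(E_n)\to1$ along it, for each $n$. Hence $\nu(E_n)\ge e^{-C}/2$ for all $n$. But $\nu(E_n)\to0$, since $\nu$ is ergodic and $\nu[w]>0$.
\end{proof}

The next lemma is the source of exponential tails.

\begin{Lemma}\label{l:long}
Let $\mu_k$ be horseshoe measures of sets $W_k\subset\ca_i$ of orders $n_k\to\infty$. If $h_{\mu_k}(f)\ge h$ for all $k$, then $(\mu_k)$ is not maximizing for $\psi$.
\end{Lemma}

\begin{proof}
We first show that $\hat\mu_k(\Omega_i)\le1/n_k$. Write $n=n_k$. A typical orbit is cut into segments of length $n$, each following a branch in $W_k$ between points of $\overline{U_i}$. Consider one, say $x_0=a(x_n)$ with $a\in W_k$, and suppose that $\hat f^s\hat x\in\Omega_i$ for some $0<s<n$. The good branch $a^{[n-s]}$ sends $x_n\in\overline{U_i}$ to $x_s\in U_i$. Some good branch $\gamma$ of order $s$ sends $x_s\in U_i$ to $x_0\in\overline{U_i}$. Both lie in $\cs_i$, by Lemma~\ref{l:nested}(2), and $a=\gamma a^{[n-s]}$. This contradicts $a\in\ca_i$, and the bound follows.

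By \eqref{e:capture}, after passing to a subsequence there is $j$ with $\hat\mu_k(\Omega_j)\ge\tau_1$ for all $k$. A $\mu_k$-typical orbit avoids the critical set and visits both $\pi(\Sigma_i)$ and $\pi(\Sigma_j)$ infinitely often. So $i\to j\to i$, by \eqref{e:link}. If the sequence were maximizing, Lemmas~\ref{l:force} and~\ref{l:words} would give $\liminf\hat\mu_k(\Omega_i)>0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}
Carry out the construction of Section~\ref{s:induced} with a threshold $h$ of $\psi$. Every maximizing sequence eventually has entropy at least $h$. So some index is active, by \eqref{e:capture}. Also, there are $C,\varepsilon>0$ such that
\begin{equation}\label{e:tail}
\sum_{a\in\ca_i,\ |a|=n}e^{\Psi_a}\le Ce^{(P(\psi)-\varepsilon)n}\qquad\text{for all $i$ and $n$}.
\end{equation}
Otherwise \eqref{e:horse} would give a maximizing sequence contradicting Lemma~\ref{l:long}.

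\smallskip\noindent\emph{Proof of (1).}
Let $i$ be active. By Lemma~\ref{l:words} and \eqref{e:tail}, the Gibbs measure of $\Phi$ on $\Sigma_i$ gives exponentially small mass to $\{R=n\}$. It is the induced measure of some $\mu^{(i)}$, which is an expanding equilibrium state by (S2) and \eqref{e:kac}.

Conversely, an expanding equilibrium state $\mu$ has entropy at least $h$, so it charges some $\Omega_i$. Any such $i$ is active, and the induced measure attains equality in (S2). Thus
\begin{equation}\label{e:ident}
\text{an expanding equilibrium state that charges $\Omega_i$ equals $\mu^{(i)}$.}
\end{equation}
This proves existence and finiteness.

The measure $\mu^{(i)}$ is a factor of the Young tower over $(\Sigma_i,\nu_\Phi)$ with height $R$. Good branches contract exponentially, so H\"older observables lift to H\"older observables on the tower. Let $q$ be the greatest common divisor of the values of $R$. On the levels divisible by $q$, the $q$-th iterate is a tower with exponential tails and coprime return times. By Young's theorem \cite[Theorem 3]{You}, such a tower has exponential decay of correlations between H\"older and bounded observables. This property passes to the original map by projection.

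\smallskip\noindent\emph{Proof of (2).}
Fix a norm on $\mathcal V$. For $\psi'\in\mathcal V$ we have $|\cf_{\psi'}-\cf_\psi|\le C\|\psi'-\psi\|$ on $\ce(f)$, and $|\Psi'-\Psi|\le C\|\psi'-\psi\|R$. So $P$ is continuous on $\mathcal V$, and all $\psi'$ near $\psi$ are high entropy potentials with the same threshold.

Let $i$ be active for $\psi$. By \eqref{e:tail}, $P_{\Sigma_i}(\Psi'-zR)$ is finite for $(\psi',z)$ near $(\psi,P(\psi))$. By (S3) it is analytic there, with $z$-derivative at most $-1$. Its zero $z=P_i(\psi')$ is therefore analytic in $\psi'$. Lemma~\ref{l:neg} gives $P_i(\psi')\le P(\psi')$.

Let $\mu'$ be an expanding equilibrium state of $\psi'$, and choose $j$ with $\hat\mu'(\Omega_j)\ge\tau_1$. If $\psi'$ is close enough to $\psi$, then $j$ is active for $\psi$. This is because there are finitely many indices, and equilibrium states of potentials tending to $\psi$ form a maximizing sequence for $\psi$. Lemma~\ref{l:words}, applied to $\psi'$, gives $P(\psi')=P_j(\psi')$. So near $\psi$ the pressure is the maximum of the $P_i$ over the active indices.

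\smallskip\noindent\emph{Proof of (3).}
Let $i$ and $j$ be active for $\psi$. By Lemma~\ref{l:trans}, $i\to\varrho^kj\to i$ for some $k$. Gibbs measures have full support, so Lemma~\ref{l:force} shows that the equilibrium state $\varrho^k_*\mu^{(j)}$ charges $\Omega_i$. By \eqref{e:ident} it equals $\mu^{(i)}$. Hence all the $\mu^{(i)}$ project to one measure on $M$, which proves uniqueness.

Now take $\psi'$, $\mu'$ and $j$ as in the proof of (2). The same argument shows that $\varrho^k_*\mu'$ charges $\Omega_i$. So $i$ is active for $\psi'$, and $P(\psi')=P_i(\psi')$. Thus $P$ is analytic near $\psi$.

Finally, return to the original map and suppose that it is exact. Write the equilibrium state as $\mu=\frac1q\sum_jf^j_*\mu'$, with $\mu'$ exponentially mixing for $f^q$. The map $f^q$ is strongly transitive, $S_q\psi$ is admissible for it, and $H(f^q)\le qH(f)$. Averaging an ergodic $f^q$-invariant measure over $q$ iterates divides its entropy and free energy by $q$. So $S_q\psi$ is a high entropy potential for $f^q$, and each $f^j_*\mu'$ is an expanding equilibrium state for it. By uniqueness, $\mu'=\mu$. Decay of correlations at all times follows by composing one observable with $f^j$, $0\le j<q$.
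\hfill$\square$

\subsection{Proof of Theorem~\ref{B}}
By Theorem~\ref{D} and the variational principle, $\ce(f)\neq\emptyset$ and $P(0)=\htop(f)$. Let $Y\subset\RR^2$ be the closure of the bounded set $\{(h_\mu(f),\Lambda(\mu)):\mu\in\ce(f)\}$. Then $P(t)=\max_{(y,\lambda)\in Y}(y-t\lambda)$.

The points of $Y$ attaining this maximum are exactly the limits of maximizing sequences. They satisfy $y=P(t)+t\lambda$, and the extreme values of $-\lambda$ among them are $P'(t^-)$ and $P'(t^+)$. So $-t\log J$ is a high entropy potential exactly when $t\in I(f)$.

This condition is open, as we saw in the proof of Theorem~\ref{A}(2), and it holds at $t=0$. By convexity, the intercept of a tangent line does not increase as its point of tangency moves away from $0$. So $I(f)$ is an interval. The remaining claims follow from Theorem~\ref{A}, together with the fact that $s\mapsto h_{\mu_t}(f)-s\Lambda(\mu_t)$ is a supporting line of $P$ at $t$.
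\hfill$\square$

\section{Applications}\label{s:app}

\subsection{Maps with an absolutely continuous invariant measure}

\begin{proof}[Proof of Theorem~\ref{C}]
(1) By Theorem~\ref{D}, $\mu_1$ is expanding, so $\log J$ is integrable. Pesin's formula holds for absolutely continuous invariant measures of $C^2$ maps with $\log J$ integrable \cite{Liu}, and it gives $h_1=\Lambda(\mu_1)$. Ruelle's inequality gives $h_\mu(f)\le\Lambda(\mu)$ on $\ce(f)$. Therefore
$$P(1)=0,\qquad P(t)\ge(1-t)h_1.$$
Fix $h\in(H,h_1)$ and let $0\le t<1$. An expanding measure of entropy less than $h$ has free energy at most $(1-t)h<P(t)$. So $t\in I(f)$, with the same threshold $h$ for all these $t$.

Build the induced maps for this $h$, and let $\Psi$ be induced by $-\log J$. An ergodic lift of $\mu_1$ to the cyclic extension charges some $\Omega_i$. By Lemma~\ref{l:words} and (S2), its induced measure $\nu_1$ is the Gibbs measure of $\Psi$, and $P_{\Sigma_i}(\Psi)=0$. Note that $\int R\,d\nu_1<\infty$. By Lemmas~\ref{l:trans} and~\ref{l:force}, some ergodic lift of $\mu_t$ also charges $\Omega_i$. Its induced measure $\nu_t$ is the Gibbs measure of $t\Psi-P(t)R$, which has zero pressure. The constants in (S1) are uniform in $t\in[0,1]$.

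We claim that $R$ is uniformly integrable with respect to $\nu_t$ as $t\uparrow1$. For integers $n\ge1$ and $0\le l\le mn\log L$, let $W_{n,l}$ be the set of $a\in\ca_i$ with $|a|=n$ and $l\le-\Psi_a<l+1$. Let $N_{n,l}$ be its cardinality. Apply Lemma~\ref{l:long} to $-\log J$ and the horseshoe measures of these sets with equal weights. It gives $\varepsilon>0$ such that, for all large $n$ and all $l$,
$$N_{n,l}\le e^{hn}\qquad\text{or}\qquad N_{n,l}\le e^{l-\varepsilon n}.$$
Regard $W_{n,l}$ as a union of cylinders. The Gibbs property gives
$$\nu_t(W_{n,l})\le CN_{n,l}\,e^{-tl-(1-t)h_1n}.$$
In the first case, convexity of the exponential bounds this by
$$CN_{n,l}\big(e^{-l}+e^{-h_1n}\big)\le C'\nu_1(W_{n,l})+Ce^{-(h_1-h)n}.$$
In the second case it is at most $Ce^{-\varepsilon n+(1-t)l}\le Ce^{-\varepsilon n/2}$, for $t$ near $1$. Summing over $l$, we get
$$\nu_t(R=n)\le C''\big(\nu_1(R=n)+e^{-\varepsilon'n}\big)$$
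for some $\varepsilon'>0$. This proves the claim.

There are finitely many symbols of each order, so the measures $\nu_t$ are tight. Any limit as $t\uparrow1$ is an invariant Gibbs measure of $\Psi$, and hence equals $\nu_1$. By uniform integrability, \eqref{e:dist} and \eqref{e:kac}, we have $\int\psi\,d\mu_t\to\int\psi\,d\mu_1$ for every admissible $\psi$. In particular $\mu_t\to\mu_1$ and $\Lambda(\mu_t)\to h_1$. Hence $P'(1^-)=-h_1$ and $h_{\mu_t}(f)=P(t)+t\Lambda(\mu_t)\to h_1$.

\smallskip
(2) If $1\in I(f)$, apply Theorem~\ref{B}. If not, then $P'(1^+)\ge-H$ by the definition of $I(f)$, since $P(1)=0$ and $P'(1^-)=-h_1<-H$.

\smallskip
(3) Suppose that $1\in I(f)$, and take $h$ above to be a threshold of $-\log J$. Then $\nu_1(R\ge n)\le Ce^{-\varepsilon n}$. Regard $U=U_i$ as an open subset of $M$, contained in $X$. Bounded distortion and the Gibbs property give $\vol w(U)\asymp\nu_1[w]$ for all $w\in\cs_i$.

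So the domains of the maps $F^k$ have volume bounded below. If the domain of $F$ did not have full volume in $U$, bounded distortion would make these volumes tend to zero. Thus almost every point of $U$ has an infinite itinerary, and
\begin{equation}\label{e:voltail}
\vol\{x\in U:R(F^kx)\ge n\}\le Ce^{-\varepsilon n}\qquad\text{for all $k$ and $n$}.
\end{equation}

Let $z\in\cc$ have period $q$. By strong transitivity, some $x^*\in U$ is mapped to $z$ by an iterate. Let $n$ be large and $x\in B_n=B(x^*,(2L)^{-n})$. The first $n$ iterates of $x$ stay within $2^{-n}$ of those of $x^*$. So $J(f^jx)\le C2^{-n}$ for at least $n/(2q)$ values of $j<n$. Hence $|\det Df^n(x)|\le e^{-cn^2}$, for a constant $c>0$.

Suppose that $x$ has an infinite itinerary. Let $F^{k+1}x$ be its first return that occurs at time $n$ or later, so that $k<n$. Then
$$1\le|\det DF^{k+1}(x)|\le e^{-cn^2}L^{mR(F^kx)}.$$
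Thus $R(F^kx)\ge c'n^2$, with $c'>0$. By \eqref{e:voltail}, $\vol B_n\le Cne^{-\varepsilon c'n^2}$. This is impossible for large $n$, because $\vol B_n\asymp(2L)^{-mn}$.
\end{proof}

\begin{Remark}
In Theorem~\ref{C}, for $0\le t<1$, the measure $\mu_t$ is the only maximizer of $h_\mu(f)-t\sum_j\lambda_j^+(\mu)$ among \emph{all} ergodic measures. Indeed, a measure that is not expanding has entropy at most $H$. By Ruelle's inequality, its value is at most $(1-t)H<P(t)$.
\end{Remark}

\subsection{Viana maps}\label{s:viana}
Let $d\ge16$ be an integer. Let $a_0\in(1,2)$ be such that $x\mapsto a_0-x^2$ is not renormalizable and has a strictly preperiodic critical point. For small $\alpha>0$ there are a compact interval $I_0\subset(-2,2)$, a number $c>0$ and a $C^3$ neighborhood $\mathcal N$ of $g_{a_0}$ on $M=S^1\times I_0$, such that every $f\in\mathcal N$ has the following properties.
\begin{enumerate}
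\item[(i)] It maps $M$ into its interior, and both Lyapunov exponents are at least $c$ at Lebesgue almost every point \cite{Vi,AV}.
\item[(ii)] It has an ergodic absolutely continuous invariant probability $\mu_1$, the SRB measure \cite{Al,AV}.
\item[(iii)] It is exact on $X$ \cite[Theorem C]{AV}.
\end{enumerate}

The matrix $Dg_a$ is triangular, with diagonal entries $d$ and $-2x$, so $\Gamma(g_a)=\log d$. The function $\Gamma$ is upper semicontinuous in the $C^1$ topology, and maps near $g_{a_0}$ preserve a horizontal cone field. So, shrinking $\mathcal N$, we may assume that every $f\in\mathcal N$ has $\Gamma(f)\le\log d+c/3$ and upper Lyapunov exponent at least $\log d-c/3$. The elements of $\mathcal N$ are the {\bf\em Viana maps}.

\begin{proof}[Proof of Corollary~\ref{E}]
By Pesin's formula and \eqref{e:Gamma},
$$h_{\mu_1}(f)\ge\log d+2c/3>\Gamma(f)\ge H(f).$$
The first assertions now follow from Theorems~\ref{A}, \ref{B} and~\ref{C}.

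It is classical that $a_0$ is a limit of parameters $a$ for which $0$ is periodic under $x\mapsto a-x^2$. For such $a$ close to $a_0$ we have $g_a\in\mathcal N$, and $(0,0)$ is a periodic critical point of $g_a$. By Theorem~\ref{C} there is a first order phase transition at $t=1$, with $P'(1^+)\ge-H\ge-\log d$. By convexity, $P(t)\ge(1-t)\log d$ for $t>1$.

On the other hand, $\log d$ is a Lyapunov exponent of every ergodic measure of $g_a$. So every $\mu\in\ce(g_a)$ has $\Lambda(\mu)>\log d$, and for $t>1$,
$$h_\mu(g_a)-t\Lambda(\mu)\le(1-t)\Lambda(\mu)<(1-t)\log d.$$
Hence $P(t)=(1-t)\log d$, and no expanding measure attains this value.
\end{proof}

\end{document}
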